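\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\z{\mathbb Z}
\def\R{\mathbb R}
\def\p{\mathbb P}
\def\e{\mathbb E}
\def\LL{\mathcal L}
\def\FF{\mathcal F}
\def\BB{\mathcal B}
\def\WW{\mathcal W}
\def\ZZ{\mathcal Z}
\def\KK{\mathcal K}
\def\ball{{\rm B}}
\def\ann{{\rm A}}
\def\dd{{\rm d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\Es}{Es}

\title{Scaling limit of subcritical loop percolation in $\z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the clusters of the random walk loop soup in $\z^3$ at intensities below the annulus-crossing threshold $\alpha_1\ge 1/2$ of Chang and Sapozhnikov. Cai and Ding recently constructed a scaling limit for the metric graph model at the single intensity $1/2$, where the Gaussian free field is available. For the lattice model and all but countably many $\alpha<\alpha_1$, we prove that the rescaled clusters converge in law, that the limit is invariant under translations, rotations and dilations, and that the one-arm exponent exists. The proof rests on an estimate for loops that come close to a cluster without meeting it. This estimate shows that thickening all the loops has less effect than a small increase of the intensity.
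\end{abstract}

\subjclass[2020]{60K35, 60F05, 60J45, 82B43}
\keywords{Loop soup, percolation, scaling limit, one-arm exponent, intersection probabilities.}

\maketitle

\section{Introduction}

A loop is a closed nearest-neighbor path in $\z^3$, considered up to cyclic shifts. The loop measure $\mu$ is obtained by giving the weight $6^{-n}/n$ to each rooted loop of length $n$. The random walk loop soup $\LL^\alpha$ is the Poisson process of loops with intensity $\alpha\mu$. We view a loop as the set of its vertices, and we write $\LL^\alpha_{\le s}$ for the loops of $\LL^\alpha$ with diameter at most $s$.

In a family of subsets of $\R^3$, a \emph{chain} is a finite sequence of members in which consecutive members intersect. A \emph{cluster} is the union of a maximal collection of members joined by chains. Let $\ball(x,r)$ be the closed Euclidean ball and $\ball(r):=\ball(0,r)$. The family \emph{crosses} $\ann(x;r,R)$ if one of its clusters meets both $\ball(x,r)$ and $\ball(x,R)^c$. Put
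\[
\pi_\alpha(r,R):=\p\big(\LL^\alpha\text{ crosses }\ann(0;r,R)\big),
\]
so that $\pi_\alpha(0,n)$ is the one-arm probability.

Loop percolation was introduced by Le Jan and Lemaire \cite{LJL}. Chang and Sapozhnikov \cite{CS} and Lupu \cite{Lupu16} proved that its critical intensity $\alpha_c$ is positive. Chang and Sapozhnikov also introduced the threshold
\[
\alpha_1:=\sup\Big\{\alpha>0:\ \limsup_{r\to\infty}\pi_\alpha(r,\beta r)<1\text{ for some }\beta>1\Big\}\le\alpha_c,
\]
which is expected to equal $\alpha_c$. The lattice soup is dominated by the metric graph soup of \cite{Lupu16}. At intensity $1/2$, the latter crosses $\ann(0;r,R)$ with probability of order $(r/R)^{1/2}$ (Cai and Ding \cite[Theorem 1.2]{CD24}). Hence $\alpha_1\ge1/2$, and no better lower bound is known for $\alpha_c$ itself, see \cite[Section 1.4]{Gao}. By \cite[Theorems 1.3 and 1.5]{CS}, for every $\alpha<\alpha_1$ there are $c,C>0$ such that
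\begin{equation}\label{eq:CS}
c\,n^{-1+c}\le\pi_\alpha(0,n)\le C\,n^{-c},\qquad n\ge1 .
\end{equation}
The model thus behaves like a critical one on a whole interval of intensities. This raises two questions: do the clusters have a scaling limit, and does $\pi_\alpha(0,n)$ have an exponent?

In the plane, the outer boundaries of the clusters converge to conformal loop ensembles, by van de Brug, Camia and Lis \cite{BCL} and Lupu \cite{Lupu19}. In $\R^3$, the clusters of the Brownian loop soup of Lawler and Werner \cite{LW} were studied by Cai and Ding \cite{CD25}, Jego and Lupu \cite{JL} and Gao \cite{Gao}. That model is exactly scale invariant, and its one-arm exponent is known to exist.

For the metric graph soup at intensity $1/2$, Cai and Ding \cite{CD26} recently proved that the clusters have a conformally invariant scaling limit. Their proof uses the Gaussian free field. The limiting clusters are strictly larger than those of the Brownian loop soup. So microscopic loops can matter in the limit, and the convergence of the large loops \cite{SS,Qian} does not imply that of the clusters.

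For the lattice model in $\z^3$, to our knowledge neither question has been answered at any intensity. The sharpest estimates are due to Gao \cite{Gao}. He shows that $c\alpha n^{-1+c\alpha}\le\pi_\alpha(0,n)\le C\alpha n^{-1+C\alpha}$ for small $\alpha$, compares different intensities, and lists the power law as an open problem.

Let $\KK$ be the space of compact subsets of $\R^3$ with positive diameter, equipped with the Hausdorff distance. It is locally compact. For real $N\ge1$, define a point measure on $\KK$ by
\[
\Xi^\alpha_N:=\sum_{\mathcal C\text{ cluster of }\LL^\alpha}\delta_{N^{-1}\mathcal C}.
\]

\begin{theorem}\label{t:limit}
For all but countably many $\alpha\in(0,\alpha_1)$, the point measure $\Xi_N^\alpha$ converges in law as $N\to\infty$, for the vague topology. The law of the limit $\Xi^\alpha$ is invariant under translations, rotations and dilations of $\R^3$.
\end{theorem}

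\begin{theorem}\label{t:exponent}
For all but countably many $\alpha\in(0,\alpha_1)$, there exists $\xi(\alpha)\in(0,1)$ such that
\[
\pi_\alpha(0,n)=n^{-\xi(\alpha)+o(1)},\qquad n\to\infty .
\]
\end{theorem}

\begin{remark}
(i) The limit is not degenerate. By \eqref{eq:vague} and Lemma \ref{l:cross} (ii) below, it can be coupled with a Brownian loop soup of intensity $\alpha$ so that every Brownian loop lies in an atom of $\Xi^\alpha$.

(ii) We do not prove that the exceptional sets are empty, that $\alpha_1=\alpha_c$, or that the atoms of $\Xi^\alpha$ are the closures of the Brownian clusters. See also Remark \ref{r:end}.
\end{remark}

Both theorems follow from a comparison between different meshes. Let $A_1,\dots,A_k$ be closed balls of positive radius. A \emph{connection event} $E$ is a property of families of sets that is built, by finite unions and intersections, from properties of the form
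\[
\text{``some cluster meets $A_i$ for every $i\in I$'',}
\]
where two of the balls $(A_i)_{i\in I}$ are disjoint. We write $E^\varepsilon$ for the event obtained by adding $\varepsilon$ to all the radii, and $gE$ for the image of $E$ under a similarity $g$. Put $P_N(\alpha,E):=\p(\LL^\alpha\in NE)$.

\begin{proposition}\label{p:compare}
Let $0<\alpha<\alpha'<\alpha_1$. For every connection event $E$, every $\varepsilon>0$ and every rotation $O$,
\[
\limsup_{N\to\infty}P_N(\alpha,E)\le\liminf_{N\to\infty}P_N(\alpha',OE^\varepsilon).
\]
\end{proposition}

Our starting point is the method used by Bai, Delmas and Hu \cite{BDH} for the branching capacity of a random walk range. They replace a thin random set by a small neighborhood, for which the limit is accessible. They then show that an independent random object is unlikely to meet the neighborhood and miss the set. For this they let a random walk run against the other set, and use a uniform hitting estimate of the kind introduced by Lawler \cite{Lawler}. We apply this idea to a loop and a cluster, at all scales and under the conditioning that the loop is pivotal. The result is Proposition \ref{p:thick}: raising the intensity slightly does more than thickening each loop by a small fraction of its diameter and adding a sparse soup of balls.

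Once thickening is allowed, we can exchange the microscopic part of the soup (Proposition \ref{p:exchange}). The balls make local connections almost independent of the realization of the microscopic loops. By compactness, there are then two very different meshes whose microscopic loops have almost the same effect. We replace the coarser mesh by the finer one, slightly rotated and dilated. By iterating, we reach every sufficiently fine mesh and every orientation.

The comparison of pivotal probabilities goes back to Aizenman and Grimmett \cite{AG}, and its use scale by scale to Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS}. Kozma \cite{Kozma} obtained a scaling limit and its symmetries by comparing lattices, as did \cite{CD26}. The combination of monotonicity and compactness is inspired by Hirsch's generic convergence theorem for monotone dynamical systems \cite{Hirsch}.

Section \ref{s:2} contains basic estimates and deduces the two theorems from Proposition \ref{p:compare}. Section \ref{s:3} proves that proposition. Thickening is treated in Section \ref{s:thick}, the exchange in Section \ref{s:exchange}, and the iteration in Section \ref{s:final}.

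We denote by $K^r$ the closed $r$-neighborhood of a set $K$, and by $\FF^r$ the family of the $r$-neighborhoods of the members of $\FF$. Positive constants $c,C$ may change from line to line.

\section{Crossing estimates and proofs of Theorems \ref{t:limit} and \ref{t:exponent} by assuming Proposition \ref{p:compare}}\label{s:2}

\subsection{Loop measure and crossings of annuli}

Let $S$ be a simple random walk, started from $y$ under $P_y$, with Green function $G$. We use the Harnack inequality and the following standard facts, see \cite[Chapters 4 and 6]{LL}. A lattice ball of radius $r\ge1$ has capacity of order $r$. The number $1/\capa(V)$ is the minimum of the energy $\sum G(x,y)\nu(x)\nu(y)$ over probability measures $\nu$ on $V$. For $r\ge1$, $y\in\ball(x,r)$ and $V\subset\ball(x,r)\cap\z^3$,
\begin{equation}\label{eq:hit}
P_y\big(S\text{ hits }V\text{ before leaving }\ball(x,2r)\big)\ge c\,\capa(V)/r .
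\end{equation}
Let $\mu^{\rm B}$ be the Brownian loop measure, viewed as a measure on $\KK$. It is invariant under similarities. The coupling of Sapozhnikov and Shiraishi \cite[Theorem 2.2]{SS} (see also \cite{Qian}) shows that
\begin{equation}\label{eq:vague}
\text{the image of $\mu$ under $\gamma\mapsto a\gamma$ converges vaguely on $\KK$ to $\mu^{\rm B}$ as $a\to0$.}
\end{equation}

Let $1\le r\le R/2$, and let $\gamma$ meet both $\ball(x,r)$ and $\ball(x,R)^c$. A \emph{traversal} is a piece of $\gamma$ that starts at the first entrance into $\ball(x,r)$ after a visit to $\ball(x,R)^c$, and ends at the next exit from $\ball(x,R)$. Every visit of $\gamma$ to $\ball(x,r)$ belongs to a traversal.

\begin{lemma}\label{l:measure}
Let $1\le r\le R/2$ and let $T$ be the exit time of $\ball(x,R)$.

(i) For every set $\mathcal E$ of paths,
\[
\mu(\gamma\text{ has a traversal in }\mathcal E)\le C\,\frac rR\,\max_{y\in\ball(x,r)}P_y(S[0,T]\in\mathcal E).
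\]

(ii) We have $\mu(\gamma\text{ has a traversal})\ge c\,r/R$.

(iii) For $V_1,\dots,V_k\subset\ball(x,r)\cap\z^3$,
\[
\mu\big(\gamma\text{ meets every }V_i,\ \gamma\subset\ball(x,8r),\ \gamma\not\subset\ball(x,4r)\big)\ge c_k\prod_{i=1}^k\frac{\capa(V_i)}r .
\]
\end{lemma}

\begin{proof}
For $z$ on the outer boundary of $\ball(x,R)$, let $H(z,y)$ be the probability that the walk from $z$ first enters $\ball(x,r)$ at $y$. Then $\sum_yH(z,y)$ is of order $r/R$ and is at most $1-c$. By the Harnack inequality, $\max_zH(z,y)\le C\min_zH(z,y)$.

A loop of length $n$ has mass at most $6^{-n}$. Root it at the start of a traversal in $\mathcal E$, and sum over the number $m$ of its traversals. This bounds the measure in (i) by
\[
\sum_yP_y(S[0,T]\in\mathcal E)\sum_{m\ge1}(1-c)^{m-1}\max_zH(z,y),
\]
which gives (i). A loop with exactly one traversal has mass $6^{-n}$ and a unique such root. These loops have total mass at least $\sum_y\min_zH(z,y)$, which gives (ii).

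For (iii), count in the same way with $R=4r$, and kill the returning walk outside $\ball(x,8r)$. By \eqref{eq:hit} and the strong Markov property, the traversal meets all the $V_i$ with probability at least $\prod_i(c\capa(V_i)/r)$.
\end{proof}

The loops through a given vertex have finite mass. Together with (i) and a covering argument, this gives, for $r\ge1$ and $D>0$,
\begin{equation}\label{eq:count}
\mu\big(\gamma\cap\ball(x,r)\ne\emptyset,\ \diam\gamma>D\big)\le C\max\big(r/D,(r/D)^3\big).
\end{equation}

The next lemma is a version for loops of Lawler's estimate \cite{Lawler}.

\begin{lemma}\label{l:hittable}
For every $M$ there are $\upsilon,C>0$ with the following property. Let $1\le r\le R/2$. Apart from a set of $\mu$-measure at most $C(r/R)^M$, every loop $\gamma$ meeting $\ball(x,r)$ and $\ball(x,R)^c$ satisfies
\[
\max_{y\in\ball(x,r)}P_y\big(S\text{ leaves }\ball(x,R)\text{ before hitting }\gamma\big)\le(r/R)^\upsilon .
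\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:measure} (i), we may assume $R\ge4r$ and replace $\gamma$ by a walk $S'$ started in $\ball(x,r)$. Let $r_i=4^ir$ and $n=\lfloor\log_4(R/r)\rfloor$. For $0\le i<n$, let $V_i\subset\ball(x,2r_i)$ be the range of $S'$ from its exit from $\ball(x,r_i)$ until just before its exit from $\ball(x,2r_i)$.

The empirical measure of $m$ steps of the walk has expected energy at most $Cm^{-1/2}$. Take $m$ to be a small multiple of $r_i^2$. We see that for each $q>0$ there is $c_q>0$ such that, given the past, $\capa(V_i)\ge c_qr_i$ with probability at least $1-q$. Outside an event of probability $2^nq^{n/2}$, this holds for at least half of the indices. By \eqref{eq:hit}, the walk $S$ then avoids $S'$ with probability at most $(1-c\,c_q)^{n/2}$. It remains to take $q$ small.
\end{proof}

\begin{lemma}\label{l:cross}
Let $\alpha<\alpha_1$.

(i) For every $M$ there is $C$ such that, for all $x$, $0<s\le R$ and $t\ge1$,
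\[
\p\big(\LL^\alpha_{\le s}\text{ has a cluster of diameter at least $ts$ meeting }\ball(x,R)\big)\le C(R/s)^3\,t^{-M}.
\]

(ii) We have $\sup_{r\ge1}\pi_\alpha(r,Kr)\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Choose $\alpha'>\alpha$, $\beta>1$ and $r_0\ge1$ such that $\pi_{\alpha'}(r,\beta r)\le1-c$ for $r\ge r_0$. A crossing of $\ann(0;r,\beta r)$ depends only on the loops that meet both $\ball(\beta r)$ and $\ball(r)^c$.

(ii) Use $m$ annuli with inner radii $r_0rL^i$, where $L\ge2\beta$. The loops that are relevant to two of them have mass at most $Cm\beta/L$. So all the annuli are crossed with probability at most $(1-c)^m+Cm\beta/L$. Take $m$ large, then $L$ large.

(i) We may assume $s\ge1$. By a covering argument, it suffices to bound the probability $f_t(\alpha)$ that $\LL^\alpha_{\le s}$ crosses $\ann(0;s,ts)$. In this truncated soup, the annuli with inner radii $(2\beta)^ir_0s$ are crossed independently. Hence $f_t(\alpha')\le Ct^{-a}$ for some $a\in(0,1)$, uniformly in $s$.

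We improve this with the OSSS inequality \cite{OSSS}, as in \cite{DRT,Gao}. For an increasing Boolean function $F$ of independent bits $\omega_i$, computed by a randomized algorithm that reveals each bit with probability at most $\delta$, it gives ${\rm Var}(F)\le2\delta\sum_i{\rm Cov}(F,\omega_i)$. Here the bits record which vertex sets occur as loops.

Pick $u$ uniformly in $[s,ts]$. Reveal the loops within distance $s$ of $\partial\ball(u)$, and then explore their clusters. A loop at distance $\ell\ge4s$ from this sphere is revealed with probability at most $C(\ell/s)^{-a}$. So we can take $\delta=Ct^{-a}$ at all intensities up to $\alpha'$. By Russo's formula, $f_t(1-f_t)\le Ct^{-a}f_t'$ on $[\alpha,\alpha']$. For large $t$ we have $f_t\le1/2$ on this interval, and integration gives $f_t(\alpha)\le\exp(-ct^a)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:limit} by assuming Proposition \ref{p:compare}}

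Let $\alpha<\alpha_1$ and $0<\theta<\varepsilon<1\le R$. By Lemma \ref{l:cross} (i), the following holds with probability tending to $1$ as $\theta\to0$, uniformly in $N$:
\begin{equation}\label{eq:anchor}
\begin{gathered}
\text{every cluster of $N^{-1}\LL^\alpha$ of diameter at least $\varepsilon$ that meets $\ball(R)$}\\
\text{contains a loop of diameter larger than $\theta$ that meets $\ball(R+1)$.}
\end{gathered}
\end{equation}
By \eqref{eq:count}, the number of these clusters is therefore tight. By Lemma \ref{l:cross} (ii), so are their diameters. Thus $(\Xi_N^\alpha)$ is tight. In any subsequential limit $\Xi$, finitely many atoms of diameter larger than $\varepsilon$ meet a given ball.

We claim that almost surely $\Xi$ is simple and none of its atoms contains another. Let $\sigma>0$ be small. Suppose that two distinct clusters as in \eqref{eq:anchor} satisfy $\mathcal C\subset(\mathcal C')^\sigma$, and let $\gamma\subset\mathcal C$ be the loop given by \eqref{eq:anchor}. After $\gamma$ is removed, $\mathcal C'$ is still a cluster, and it comes within distance $\sigma$ of the lexicographically smallest point of $\gamma$. By the Mecke formula and \eqref{eq:count}, this has probability at most $C(R/\theta)^3\pi_\alpha(\sigma N,\varepsilon N/3)$. Letting $N\to\infty$, then $\sigma\to0$, then $\theta\to0$ proves the claim.

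Let $E^\circ=\bigcup_{t>0}E^{-t}$ be the event $E$ with open balls. We write $\Xi\in E^\circ$ if it holds with the atoms of $\Xi$ in the role of clusters. Call $E$ rational if its centers and radii are rational.

Suppose that two point measures with the properties just proved satisfy the same rational events $E^\circ$. By local finiteness, each atom of either one is contained in an atom of the other. So the two measures are equal. The rational events $E^\circ$ thus form a countable $\pi$-system that separates the points of a standard Borel space, and their probabilities determine the law of $\Xi$. Moreover, if $\Xi$ is the limit along $(N_i)$, the portmanteau theorem and the tightness of the diameters give
\begin{equation}\label{eq:port}
\p(\Xi\in E^\circ)=\sup_{t>0}\liminf_iP_{N_i}(\alpha,E^{-t})=\sup_{t>0}\limsup_iP_{N_i}(\alpha,E^{-t}).
\end{equation}

Define
\[
\overline P(\alpha,E):=\sup_{t>0}\limsup_NP_N(\alpha,E^{-t}),\qquad
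\underline P(\alpha,E):=\inf_O\,\sup_{t>0}\liminf_NP_N(\alpha,OE^{-t}),
\]
where $O$ runs over rotations. By Proposition \ref{p:compare},
\[
\underline P(\alpha,E)\le\overline P(\alpha,E)\le\underline P(\alpha',E),\qquad\alpha<\alpha'<\alpha_1 .
\]
Exclude the countably many $\alpha$ at which one of the monotone functions $\underline P(\cdot,E)$, with $E$ rational, is discontinuous. For any other $\alpha$, any subsequential limit $\Xi$ and any rational $E$, \eqref{eq:port} gives
\[
\p(\Xi\in E^\circ)=\underline P(\alpha,E)\le\p(\Xi\in OE^\circ).
\]
The equality shows that the limit is unique. The inequality extends to all $E$ by increasing approximation. Applying it also to $OE$ and $O^{-1}$ gives rotation invariance. Dilation invariance follows from the convergence along real $N$, and translation invariance from that of $\LL^\alpha$. \qed

\subsection{Proof of Theorem \ref{t:exponent} by assuming Proposition \ref{p:compare}}

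Let $\underline\xi(\alpha)$ and $\overline\xi(\alpha)$ be the lower and upper limits of $-\log\pi_\alpha(0,n)/\log n$. Put
\[
\overline\pi_\alpha(K):=\limsup_{r\to\infty}\pi_\alpha(r,Kr),\qquad
\zeta(\alpha):=\liminf_{K\to\infty}\frac{-\log\overline\pi_\alpha(K)}{\log K}.
\]
By Lemma \ref{l:measure} (ii), $\zeta(\alpha)\le1$. We shall prove that
\begin{equation}\label{eq:sandwich}
\overline\xi(\alpha'')\le\zeta(\alpha)\le\underline\xi(\alpha),\qquad\alpha<\alpha''<\alpha_1 .
\end{equation}
Then $\overline\xi=\underline\xi$ at every continuity point of the monotone function $\underline\xi$, and \eqref{eq:CS} places the common value in $(0,1)$.

\medskip
{\bf (i) The second inequality in \eqref{eq:sandwich}.} Let $0<b<b'<\zeta(\alpha)$. Fix $m$ so large that $\overline\pi_\alpha(2^u)<2^{-b'u}$ for $u\ge m$, and that $\sum_{u\ge m}2^{b-(b'-b)u}\le1/2$.

For $u\ge m$, let $G(i,u)$ be the event that some chain starts by meeting $\ball(2^i)$, has all its loops but the last inside $\ball(2^{i+m})$, and has a last loop that leaves $\ball(2^{i+u})$. By Lemma \ref{l:measure} (i),
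\[
\p(G(i,u))\le\min\big(\pi_\alpha(2^i,2^{i+u}),\,C2^{m-u}\big).
\]
Since $b'<1$, the second term is at most $2^{-b'u}$ for all but finitely many $u$. So there is $i_0$ such that $\p(G(i,u))\le2^{-b'u}$ for all $i\ge i_0$ and $u\ge m$.

Take a chain of distinct loops from $0$ to $\ball(2^n)^c$, and start with $i=i_0$. As long as $i+m\le n$, follow the chain up to the first loop that leaves $\ball(2^{i+m})$. Let $u$ be maximal such that this loop leaves $\ball(2^{i+u})$. Then restart from the next loop, with $i+u+1$ in place of $i$. We obtain events $G(i,u)$ that occur disjointly, with $\sum(u+1)>n-m-i_0$. By the BK inequality,
\[
\pi_\alpha(0,2^n)\le2^{-b(n-m-i_0)}\sum_{l\ge0}\Big(\sum_{u\ge m}2^{b(u+1)-b'u}\Big)^l\le C2^{-bn}.
\]

{\bf (ii) The first inequality in \eqref{eq:sandwich}.} We join crossings of large capacity by extra loops, as in \cite{Gao}. Let $\alpha<\alpha'<\alpha''$, $\varepsilon\in(0,1)$ and $\zeta=\zeta(\alpha)$.

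Cover a neighborhood of $\partial\ball(K)$ by unit balls centered on this sphere. Apply Proposition \ref{p:compare} to the event that $\ball(1)$ is joined to one of them. This gives $\overline\pi_\alpha(K)\le\liminf_r\pi_{\alpha'}(r,Kr/4)$ for $K\ge6$. Hence there are arbitrarily large $L$ such that
\begin{equation}\label{eq:L}
\pi_{\alpha'}(r,2Lr)\ge cL^{-\zeta-\varepsilon}\quad\text{for all }r\ge r_0(L).
\end{equation}

Let $\theta=L^{-\varepsilon}$, let $r$ be large and let $M$ be arbitrary. By Lemma \ref{l:cross} (i), outside an event of probability $C_M\theta^M$, every cluster of $\LL^{\alpha'}$ crossing $\ann(0;r,2r)$ contains a loop $\gamma$ of diameter larger than $\theta r$ that meets $\ball(2r)$. Cover $\ball(2r)$ by $C\theta^{-6}$ balls of radius $\theta^2r$, and apply Lemma \ref{l:hittable} with radii $\theta^2r$ and $\theta r/3$. Outside another event of probability $C_M\theta^M$, the set $\gamma\cap\ball(3r)$ is hit with probability at least $1/2$ from every point of one of these balls. Its capacity is then at least $c\theta^2r$.

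Put $r_i=r_0L^i$. Let $G_i$ be the increasing event that some cluster of $\LL^{\alpha'}$ crosses $\ann(0;r_i,2r_{i+1})$ and has a trace of capacity at least $c\theta^2r_l$ on $\ball(3r_l)$, for both $l=i$ and $l=i+1$. For $L$ large, \eqref{eq:L} gives $\p(G_i)\ge cL^{-\zeta-\varepsilon}$.

On $G_0\cap\dots\cap G_{n-1}$, an independent soup of intensity $\alpha''-\alpha'$ joins two consecutive such clusters with probability at least $c\theta^4$, by Lemma \ref{l:measure} (iii). It joins the first one to $0$ with probability at least $c_L>0$. By the FKG inequality for each of the two soups,
\[
\pi_{\alpha''}(0,r_n)\ge c_L\big(cL^{-\zeta-5\varepsilon}\big)^n .
\]
Thus $\overline\xi(\alpha'')\le\zeta+5\varepsilon+C/\log L$. Let $L\to\infty$ and then $\varepsilon\to0$. \qed

\section{Comparison of meshes: Proof of Proposition \ref{p:compare}}\label{s:3}

\subsection{Objects and pivotality}

We now work with countable families $\FF$ of compact sets, called \emph{objects}. A connection event is preserved when objects are added or enlarged. When it holds, it holds for a finite subfamily. The disjointness condition on the balls $A_i$ is not needed until Section \ref{s:final}.

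An object $K$ is \emph{pivotal} if $\FF\notin E$ and $\FF\cup\{K\}\in E$. Let $U_i$ be the union of $A_i$ and of the clusters of $\FF$ that meet $A_i$. The cluster of $K$ in $\FF\cup\{K\}$ meets $A_i$ exactly when $K$ meets $U_i$. Consequently,
\begin{equation}\label{eq:piv}
\text{if $K$ is pivotal and $K'$ meets every $U_i$ that $K$ meets, then $K'$ is pivotal.}
\end{equation}

We use the FKG inequality and Russo's formula for Poisson processes \cite[Chapters 19 and 20]{LP}. The latter says that if $\FF_t$ has intensity $\lambda+t\nu$, with $\nu$ a finite signed measure, then
\[
\frac{\dd}{\dd t}\p(\FF_t\in E)=\int\p(K\text{ is pivotal for }\FF_t)\,\nu(\dd K).
\]
For a function $w\ge0$, let $\BB(w)$ be the Poisson process of balls $\ball(x,r)$ with intensity $w(r)r^{-4}\,\dd x\,\dd r$. For constant $w$ it is invariant under similarities. Distinct processes appearing in a union are independent.

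\subsection{Near intersections and thickening}\label{s:thick}

In this subsection all objects, and the balls $A_i$, are replaced by their intersections with $\z^3$. Given $\eta>0$, the \emph{thick} version of a loop $\gamma$ is $\widehat\gamma:=\gamma^{\eta\diam\gamma}$, and $\gamma$ itself is called \emph{thin}. Loops, thick loops and balls are connected subsets of $\z^3$.

\begin{proposition}\label{p:thick}
Let $0<\alpha<\alpha'<\alpha_1$, $k\ge1$, $R\ge1$ and $\varepsilon>0$. There exist $\eta,p\in(0,1)$ such that the following holds for all large $N$, with $w(r)=p\,1_{\{r\ge1\}}\min(1,N/r)$. If $E$ is a connection event whose $k$ balls lie in $\ball(R)$ and have radii at least $1/R$, then
\[
\p\big(\{\widehat\gamma:\gamma\in\LL^\alpha_{\le RN}\}\cup\BB(w)\in NE\big)\le\p\big(\LL^{\alpha'}\in NE\big)+\varepsilon .
\]
\end{proposition}

We take $\eta$ small and set
\[
J:=\log(1/\eta),\qquad p:=J^{-k-2}.
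\]
Constants may depend on $\alpha,\alpha',k,R,\varepsilon$, but not on $\eta$ or $N$. Pivotality and the sets $A_i$, $U_i$ refer to the event $NE$.

The \emph{size} of a ball is its radius, and the size of $\gamma$ or $\widehat\gamma$ is $\diam\gamma$. An object has \emph{level} $j$ if its size lies in $[2^j,2^{j+1})$. Let $n$ be the largest integer with $2^n\le RN$. Write
\[
\Es(y,V,r):=P_y\big(S\text{ leaves }\ball(y,r)\text{ before hitting }V\big).
\]
A loop $\gamma$ of diameter $D$ is \emph{good} if
\begin{equation}\label{eq:good}
\Es\big(y,\gamma,\sqrt{rD}\big)\le(r/D)^\upsilon\quad\text{whenever }1\le r\le D/\sqrt J\text{ and }\dd(y,\gamma)\le r .
\end{equation}
Here $\upsilon=\upsilon(k)>0$ is chosen in the next lemma. The other loops are \emph{bad}.

\begin{lemma}\label{l:gain}
Let $\rho=2^j\ge1$ and $x\in\R^3$.

(i) The bad loops of level $j$ that meet $\ball(x,\rho)$ have mass at most $Cp$.

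(ii) Let $j\le n$, and let $\FF$ be a family of connected subsets of $\z^3$ for which $\ball(x,8\rho)$ is pivotal. Then
\[
\mu\big(\gamma\text{ is good, of level in }[j+5,j+8],\ \gamma\subset\ball(x,128\rho),\ \widehat\gamma\text{ is pivotal}\big)\ge cJ^{-k}.
\]
\end{lemma}

\begin{proof}
(i) For each dyadic $r'\in[1,4\rho/\sqrt J]$, cover $\ball(x,4\rho)$ by $C(\rho/r')^3$ balls $\ball(x',r')$. Apply Lemma \ref{l:hittable} at each $x'$, with radii $2r'$ and $\sqrt{r'\rho}/4$. For $M$ large, the exceptional loops have total mass at most $C\sum_{r'}(r'/\rho)^{M/2-3}\le Cp$. For any other loop, take $r'\in[r,2r)$ and $x'$ with $y\in\ball(x',r')$. This gives \eqref{eq:good}, with $\upsilon$ equal to a third of the exponent in Lemma \ref{l:hittable}.

(ii) Suppose that $U_i$ contains a point $x_0\in\ball(x,8\rho)$. The set $U_i$ is connected and has diameter at least $\rho/R^2$. Put $a=\max(\eta\rho,1)$. We can choose $x_1,\dots,x_{m-1}\in U_i\cap\ball(x_0,\rho)$ with $|x_l-x_0|\in[4la,4la+1)$, where $m\ge1$ is of order $\rho/a$. The average of the normalized equilibrium measures of the balls $\ball(x_l,\eta\rho)$ has energy at most
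\[
C\,\frac{1+\log m}{ma}\le\frac{CJ}\rho .
\]
Hence $V_i:=U_i^{\eta\rho}\cap\ball(x,16\rho)$ has capacity at least $c\rho/J$.

Apply Lemma \ref{l:measure} (iii) to these sets with $r=16\rho$. We obtain loops of total mass at least $cJ^{-k}$, with diameters in $[48\rho,256\rho]$. Their thick versions are pivotal by \eqref{eq:piv}. By (i), the bad ones have mass at most $Cp$.
\end{proof}

Call a Poisson process of objects \emph{$j$-admissible} if it consists of
\begin{itemize}
\item good thin loops of level at most $j$, with intensity at most $\alpha'\mu$;
\item good thick loops and balls, all of level at least $j$.
\end{itemize}
The following lemma is our estimate on near intersections. Its exceptional event is increasing. This is what will let us use it under the conditioning on pivotality.

\begin{lemma}\label{l:near}
Let $j\le n$, $\rho=2^j$ and $x\in\R^3$, and let $\FF$ be $j$-admissible. There is an increasing event $D_x$, depending only on the thin loops contained in $\ball(x,8\rho)$, such that $\p(D_x)\le\eta$ and, outside $D_x$, for each $i$,
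\begin{equation}\label{eq:near}
\mu\big(\gamma\text{ has level }j,\ \gamma\subset\ball(x,4\rho),\ \dd(\gamma,U_i)\le2\eta\rho,\ \gamma\cap U_i=\emptyset\big)\le Cp .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $2\eta\rho\ge1$, since otherwise there is no such loop. It is enough to show that, outside $D_x$,
\begin{equation}\label{eq:escape}
\Es(y,U_i,\rho/8)\le Cp\quad\text{for all }y\in\ball(x,4\rho)\text{ with }\dd(y,U_i)\le2\eta\rho .
\end{equation}
Indeed, cover $\ball(x,4\rho)$ by boundedly many balls of radius $\rho/8$. A loop in \eqref{eq:near} has a traversal, with radii $\rho/8$ and $\rho/4$, that visits such a point $y$ in the inner ball and then avoids $U_i$. Lemma \ref{l:measure} (i) and the strong Markov property give \eqref{eq:near}.

Let $\theta=J^{-1/4}$ and $\Lambda=J^b$, where $b=b(k)\ge1$ is large. Put $s_l=(8\Lambda)^l\eta\rho$, and let $m$ be maximal with $s_m\le\eta^{3/4}\rho$. Then $m$ is of order $J/\log J$.

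Let $D_x$ be the event that there is $z\in\eta\rho\,\z^3$, with $|z-x|\le5\rho$, such that for at least half of the indices $1\le l\le m$, the thin loops of diameter at most $\theta s_l$ cross $\ann(z;s_l/2,s_l)$. For fixed $z$ these crossings are independent. By Lemma \ref{l:cross} (i) at intensity $\alpha'$,
\[
\p(D_x)\le C\eta^{-3}\,2^m\big(C_M\theta^M\big)^{m/2}\le\eta,
\]
if $M$ is large and $\eta$ is small.

Suppose that $D_x$ fails. Let $y$ be as in \eqref{eq:escape}, and choose $z\in\eta\rho\,\z^3$ within distance $\eta\rho$ of $y$. By a \emph{piece} we mean $A_i$ or one of the objects that form $U_i$.

\medskip
{\bf Case 1:} for some $1\le l\le m$, a piece of size at least $\Lambda s$ meets $\ball(z,s)$, where $s=s_l$.

Suppose first that this piece is a ball, or a thick loop of size at least $\Lambda s/\eta$. Then it contains a ball of radius $\Lambda s$ within distance $2s$ of $y$. The walk has probability at least $c$ of hitting this ball at each dyadic scale between $4s$ and $\Lambda s$. So $\Es(y,U_i,\rho/8)\le C\Lambda^{-c}$.

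Otherwise the piece comes from a good loop $\gamma$ of diameter $D\in[\Lambda s,\Lambda s/\eta]$. For a thin loop, the upper bound holds because $D<2\rho$. We have $\dd(y,\gamma)\le r:=2s+\eta D$, and
\[
r/D\le3/\Lambda\le J^{-1/2},\qquad\sqrt{rD}\le2\Lambda s/\sqrt\eta\le2\Lambda\eta^{1/4}\rho\le\rho/8 .
\]
By \eqref{eq:good}, $\Es(y,U_i,\rho/8)\le(3/\Lambda)^\upsilon$. For $b$ large, both bounds are at most $Cp$.

\medskip
{\bf Case 2:} for each $1\le l\le m$, all pieces meeting $\ball(z,s_l)$ have size less than $\Lambda s_l$.

Since $\Lambda s_m<\rho/R^2$, all these pieces are thin loops. A chain leads from $\ball(z,3\eta\rho)$ to $A_i$, and it crosses all the annuli. As $D_x$ fails, for at least half of the indices $l$ the set $U_i$ contains a good loop $\gamma$ of diameter $D\in(\theta s_l,\Lambda s_l)$ with a point $v\in\ball(z,s_l)$.

Put $r=D/\sqrt J\ge1$. Apply \eqref{eq:hit}, with radius $2\max(s_l,D)$, at the exit time of $\ball(z,s_l)$. The walk reaches $\ball(v,r)$ before leaving $\ball(z,4\Lambda s_l)$ with probability at least $c\theta/\sqrt J=cJ^{-3/4}$. From there, by \eqref{eq:good}, it hits $\gamma$ before leaving $\ball(z,s_{l+1})$ with probability at least $1/2$. Since $s_{m+1}\le\rho/16$,
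\[
\Es(y,U_i,\rho/8)\le(1-cJ^{-3/4})^{m/2}\le\exp(-J^{1/5})\le p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:thick}]
We may use all the loops of level at most $n$. Replace each bad thick loop by a ball centered on the loop, of twice its size. By Lemma \ref{l:gain} (i), the balls of level $j$ centered in a given $\ball(x,2^j)$ still have mass at most $Cp$. The resulting process is $0$-admissible.

We modify it in steps $j=0,\dots,n$. Step $j$ does three things:
\begin{itemize}
\item it replaces the thick loops of level $j$ by their thin versions;
\item it deletes the balls of level $j$;
\item it adds good thick loops of levels $j+5,\dots,j+8$ with intensity $J^{-1}\mu$.
\end{itemize}
The intensity of loops never exceeds $(\alpha+4/J)\mu\le\alpha'\mu$. We claim that no step decreases the probability of $NE$.

Let $\rho=2^j$. Assign each loop or ball of level $j$ to a point $x\in\rho\,\z^3$ within distance $\rho$ of the loop, or of the center of the ball. The object then lies in $\ball(x,4\rho)$. By monotone convergence, we may keep only the objects of level $j$ assigned to a finite set of points $x$. We then add only loops contained in the corresponding balls $\ball(x,128\rho)$.

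Interpolate linearly between the intensities before and after the step. This gives $j$-admissible processes $\FF_t$, $0\le t\le1$. Let $\Pi_x$ be the event that $\ball(x,8\rho)$ is pivotal for $\FF_t$. We bound the three contributions to Russo's formula.

By Lemma \ref{l:gain} (ii), the added loops contribute at least $cJ^{-k-1}\sum_x\p(\Pi_x)$, because each loop is counted for boundedly many $x$. Deleting the balls costs at most $Cp\sum_x\p(\Pi_x)$.

Thinning costs only when $\widehat\gamma$ is pivotal and $\gamma$ is not. If $\gamma$ is assigned to $x$, then $\Pi_x$ occurs, and by \eqref{eq:piv} the loop $\gamma$ is as in \eqref{eq:near} for some $i$. By Lemma \ref{l:near} and \eqref{eq:count}, the cost is at most
\[
C\sum_x\big(p\,\p(\Pi_x)+\p(\Pi_x\cap D_x)\big).
\]
Condition on the objects that are not contained in $\ball(x,8\rho)$. They determine whether $\FF_t\cup\{\ball(x,8\rho)\}\in NE$. The event $\{\FF_t\notin NE\}$ is decreasing and $D_x$ is increasing. So the FKG inequality gives $\p(\Pi_x\cap D_x)\le\eta\,\p(\Pi_x)$. Altogether, for $\eta$ small,
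\[
\frac{\dd}{\dd t}\p(\FF_t\in NE)\ge\big(cJ^{-k-1}-Cp-C\eta\big)\sum_x\p(\Pi_x)\ge0 .
\]
This proves the claim.

After step $n$, we are left with a subfamily of $\LL^{\alpha'}$ and with some objects of level larger than $n$. By Lemma \ref{l:cross} (ii), choose $R'\ge R$ such that $\pi_{\alpha'}(RN,R'N)\le\varepsilon/2$ for all $N$. The objects of level larger than $n$ that meet $\ball(R'N)$ have mass at most $C(p+1/J)\le\varepsilon/2$. If none is present and $\LL^{\alpha'}$ does not cross $\ann(0;RN,R'N)$, then only thin loops matter for $NE$.
\end{proof}

\subsection{Exchange of the microscopic loops}\label{s:exchange}

Objects are again subsets of $\R^3$. For $h>0$, let $E_h$ be the event $E$ in which only clusters containing an object of diameter larger than $h$ are counted.

\begin{proposition}\label{p:exchange}
Let $\alpha<\alpha_1$ and $\eta,p\in(0,1)$, and let $\mathcal S_0\subset[1,\infty)$ be unbounded. There exist $\theta\in(0,\frac1{10})$, $\kappa>0$ and an unbounded set $\mathcal S\subset\mathcal S_0$ with the following property. Let $s,s'\in\mathcal S$, and let $g$ be a linear similarity with $\|g-{\rm Id}\|\le\kappa$. Take independent processes
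\[
X\overset{\rm(law)}=\frac\theta s\,\LL^\alpha_{\le s/\theta},\qquad
Y\overset{\rm(law)}=g\,\frac\theta{s'}\,\LL^\alpha_{\le s'},\qquad
\BB=\BB\big(p\,1_{\{r\ge\theta\}}\min(1,1/r)\big),
\]
and let $X_{>\theta}$ be the loops of $X$ of diameter larger than $\theta$. Then, for every deterministic family $\WW$, every connection event $E$ and every $h\ge1$,
\[
\p\big(\WW\cup X\in E_h\big)\le\p\big(\WW^\eta\cup(X_{>\theta})^{\eta\theta}\cup Y\cup\BB\in(E^\eta)_h\big).
\]
\end{proposition}

The loops of $X$ have diameter at most $1$. The proposition replaces those of diameter at most $\theta$ by loops on another lattice. We first prove a local version.

Let $\BB_t=\BB(t\,1_{[\theta,1/2]})$, coupled so as to increase with $t$. Let $\BB'$ be obtained from $\BB_{p/8}$ by doubling the radii. It is dominated by the balls of $\BB$ of radius at most $1$. Put
\[
\ZZ:=(X_{>\theta})^{\eta\theta}\cup Y\cup\BB' .
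\]
Call the points of $\frac\eta{10}\z^3$ \emph{sites}, and ordered pairs of sites \emph{edges}. The balls $b_z:=\ball(z,\eta/10)$ around the sites cover $\R^3$. For an edge $e=(z,z')$ and $L\ge1$, define two indicators:
\begin{itemize}
\item $\omega^L_e=1$ if a chain of $X$ inside $\ball(z,L)$ joins $b_z$ to $b_{z'}$;
\item $\chi^L_e=1$ if a chain of $\ZZ$ inside $\ball(z,2L)$ joins $\ball(z,\eta/5)$ to $\ball(z',\eta/5)$.
\end{itemize}

\begin{lemma}\label{l:local}
Given $R\ge16$ and $\varepsilon>0$, one can choose $\theta$, $\kappa$ and $\mathcal S$ so that $\p(\omega^R_e=1,\ \chi^R_e=0)\le\varepsilon$ for all edges $e$ and all $s,s',g$ as above.
\end{lemma}

\begin{proof}
Let $\theta=2^{-M}$ with $M$ large. Tile $\R^3$ by closed cubes of side $\sigma:=\eta\theta/4$, and let $[K]$ be the union of the cubes that meet $K$. A \emph{polycube} is a union of these cubes contained in $\ball(R+4)$.

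For a set $\Gamma$ of polycubes and two polycubes $T,T'$, let $u_s(\Gamma,T,T')$ be the probability that $T$ is joined to $T'$ by a chain made of members of $\Gamma$ and of loops of $\frac\theta s\LL^\alpha_{\le s}$ contained in $\ball(R+1)$. There are finitely many triples $(\Gamma,T,T')$. So, once $M$ is fixed, we can choose an unbounded set $\mathcal S\subset\mathcal S_0$ such that
\begin{equation}\label{eq:compact}
\|u_s-u_{s'}\|_\infty\le\varepsilon/2,\qquad s,s'\in\mathcal S .
\end{equation}

Fix $e=(z,z')$. We may assume $|z-z'|\le R+1$. Let $z_0$ and $z_1$ be points nearest to $z$ in the lattices of $X$ and $Y$ respectively. Put $T=[b_z-z_0]$ and $T'=[b_{z'}-z_0]$, and drop them from the notation. Let $\Gamma_t$ consist of the sets $[K-z_0]$, where $K$ is either a loop of $X_{>\theta}$ contained in $\ball(z,R)$ or a ball of $\BB_t$ that meets $\ball(z,R+2)$. By invariance under lattice translations,
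\[
\p(\omega^R_e=1\mid X_{>\theta},\BB_t)\le u_s(\Gamma_t).
\]

The process $Y$ has the law of the image of $\frac\theta{s'}\LL^\alpha_{\le s'}$ under $\varphi(x)=z_1+gx$. If $\kappa$ is small and $\inf\mathcal S$ is large, then $|\varphi(x)-z_0-x|\le\sigma$ on $\ball(R+4)$. So $\varphi([K-z_0])\subset K^{\eta\theta}$ for all the sets $K$ involved, including $b_z$ and $b_{z'}$. Hence, for $t\le p/8$,
\[
\p(\chi^R_e=1\mid X_{>\theta},\BB_t)\ge u_{s'}(\Gamma_t).
\]
The two indicators are conditionally independent. By \eqref{eq:compact},
\begin{equation}\label{eq:var}
\p(\omega^R_e=1,\ \chi^R_e=0)\le v(t)+\varepsilon/2,\qquad v(t):=\e\big[u_s(\Gamma_t)(1-u_s(\Gamma_t))\big].
\end{equation}

Let $F_t$ be the indicator of the connection that defines $u_s(\Gamma_t)$. Then $v(t)$ is the mean variance of $F_t$ with respect to the small loops. Fix $\rho=2^{-l}$ with $4\le l\le M$. Group the small loops according to the cube $Q$ of a grid of mesh $\rho$ that contains their lexicographically smallest point. By the Efron--Stein inequality,
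\[
v(t)\le\sum_Q\p(F_t=0,\ F_t^Q=1),
\]
where $F_t^Q$ is computed after resampling the group $Q$.

All loops of this group lie within distance $2\rho$ of the center $x_Q$ of $Q$. So, on the event $\{F_t=0,F_t^Q=1\}$, every ball with radius in $(4\rho,8\rho]$ and center in $\ball(z_0+x_Q,\rho)$ is pivotal for $F_t$. These balls have mass at least $c$ for $r^{-4}\,\dd x\,\dd r$, and each is counted for boundedly many $Q$. Therefore
\[
v(t)\le C\int_{4\rho}^{8\rho}\int_{\R^3}\p\big(\ball(x,r)\text{ is pivotal for }F_t\big)\,\frac{\dd x\,\dd r}{r^4},
\]
with an absolute constant $C$.

The left side does not depend on $l$. Summing over $l$ and using Russo's formula gives $(M-3)\,v(t)\le C\frac{\dd}{\dd t}\e F_t$. Since $0\le F_t\le1$, there is $t\le p/8$ with $v(t)\le C/(p(M-3))$. We choose $M$ so that this is at most $\varepsilon/2$, and conclude by \eqref{eq:var}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exchange}]
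{\bf Step 1: reduction to edges.} Edges with $|z-z'|\le\eta/2$ are \emph{short}, and are always open. Let $\omega$ be a configuration of open and closed states on the other edges. Two sets are \emph{linked} if one meets $b_z$ and the other meets $b_{z'}$, for some open edge $(z,z')$.

Define the event $\widehat E$ for $(\WW,\omega)$ in the same way as $E_h$, with two changes. Clusters are replaced by the classes of $\WW$ generated by links. A class is said to meet $A_i$ if one of its members is linked to $A_i$.

If $\WW\cup X\in E_h$, then $(\WW,\omega^L)\in\widehat E$ for all large $L$, and finitely many edges suffice. In the other direction, for every family $\WW'$ and every $R$,
\begin{equation}\label{eq:back}
(\WW',\chi^R)\in\widehat E\quad\Longrightarrow\quad(\WW')^\eta\cup\ZZ\in(E^\eta)_h .
\end{equation}
Indeed, two sets linked by a short edge are within distance $\eta$, and the $\eta$-neighborhood of a set meeting $b_z$ contains $\ball(z,\eta/5)$.

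By monotone convergence, we may start from $\omega^{L_0}$, with $L_0$ a large power of $2$, and close all but finitely many non-short edges. We shall lower these edges one at a time. Each time we compensate by adding a ball to $\WW$ with small probability.

\medskip
{\bf Step 2: lowering one edge.} There is $c_1=c_1(\alpha,\eta)>0$, independent of $\theta$, $s$ and $L$, such that $\p(\omega_e^L=0)\ge c_1$ for every non-short edge $e=(z,z')$. Indeed, by Lemma \ref{l:cross} (i), for $\eta'$ small the loops of $X$ of diameter at most $\eta'$ cross $\ann(z;\eta/10,\eta/4)$ with probability at most $1/2$. Independently, by \eqref{eq:count}, no larger loop meets $\ball(z,1)$ with probability bounded below.

Let $L\ge1$, and lower the state of one edge $e=(z,z')$. Assume that, before and after this change, the state of each non-short edge $(y,y')$
\begin{itemize}
\item is at most $\omega^L_{(y,y')}$;
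\item is an increasing function of the objects of $X$, $Y$ and $\BB'$ contained in $\ball(y,L)$.
\end{itemize}
Assume also that the two states of $e$ differ only on an event $D$ determined by the objects contained in $\ball(z,L)$.

Work with the configuration after the change, and condition on the balls added so far. Let $A$ be the event that $\widehat E$ fails. Let $\Pi$ be the event that $\widehat E$ holds once $\ball(z,6L)$ is added. The change costs at most $\p(A\cap\Pi\cap D)$. Adding a Poisson number of copies of $\ball(z,6L)$, with mean $m\le1$, gains at least $\frac m2\,\p(A\cap\Pi)$.

An edge whose state depends on objects contained in $\ball(z,3L)$ has both ends in $\ball(z,6L)$. It is irrelevant once that ball is added. So $\Pi$ is determined by the other objects, and we condition on them.

(a) If $D$ is increasing, the FKG inequality gives $\p(A\cap\Pi\cap D)\le\p(D)\,\p(A\cap\Pi)$. So $m=2\p(D)$ compensates for the change.

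(b) For general $D$, consider the non-short edges of length at most $L+1$ whose first end is in $\ball(z,2L)$. Their number $n_L$ is at most $C(L/\eta)^6$. Let $Z$ be the event that they are all closed. Let $A^*\supset A$ be the event that $\widehat E$ fails when they are all declared closed. Then $A^*\cap\Pi$ is independent of $D$, and $A^*\cap Z\subset A$. Both $A^*$ and $Z$ are decreasing, and $Z$ is determined by the objects contained in $\ball(z,3L)$. By the FKG inequality, $\p(Z)\ge c_1^{n_L}$ and
\[
\p(A\cap\Pi\cap D)\le\p(D)\,\p(A^*\cap\Pi)\le c_1^{-n_L}\,\p(D)\,\p(A\cap\Pi).
\]
So $m=2c_1^{-n_L}\p(D)$ compensates for the change.

\medskip
{\bf Step 3: the total cost.} Let $z$ be a site and $L$ a power of $2$. The balls of $\BB$ with center in $z+[0,\eta/10)^3$ and radius in $(8L,16L]$ contain $\ball(z,6L)^\eta$. They have mass at least $m(L):=c_2\,p\,\eta^3L^{-4}$, with an absolute constant $c_2\in(0,1)$. These sets of balls are disjoint for distinct $(z,L)$. So we may add $\ball(z,6L)$ with total mean $m(L)$.

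For $L=L_0,L_0/2,\dots,2R$ in turn, lower all the edges from $\omega^L$ to $\omega^{L/2}$. Here $D$ is the increasing event that a chain of $X$ inside $\ball(z,L)$ joins $b_z$ to $\ball(z,L/2)^c$. By Lemma \ref{l:cross} (i) and (a), the total mean needed at each site is at most $C_M(L/\eta)^3L^{-M}$. We fix a power of two $R=R(\alpha,\eta,p)\ge16$ such that this is at most $m(L)/2$ for all $L\ge2R$.

Finally, lower all the edges from $\omega^R$ to $\min(\omega^R,\chi^R)$, using (b) with $L=2R$. By Lemma \ref{l:local}, the total mean needed at each site is at most $C(R/\eta)^3c_1^{-n_{2R}}\varepsilon$. This is at most $m(2R)/2$ for a suitable $\varepsilon=\varepsilon(\alpha,\eta,p)$. This choice fixes $\theta$, $\kappa$ and $\mathcal S$. We conclude by \eqref{eq:back}, where $\WW'$ consists of $\WW$ and the added balls.
\end{proof}

\subsection{Proof of Proposition \ref{p:compare}}\label{s:final}

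{\bf Step 1: parameters.} Let $\delta>0$. Choose $R$ so that the balls of $E^\varepsilon$ lie in $\ball(R)$ and have radii at least $1/R$. By Lemma \ref{l:cross} (ii), we can also ensure that deleting the loops of diameter larger than $RN/2$ changes $P_N(\alpha,E)$ by at most $\delta$.

Let $\eta_0,p_0$ be given by Proposition \ref{p:thick} with error $\delta$. Take a sequence $(N_i)$ along which $P_N(\alpha,E)$ tends to its upper limit. Apply Proposition \ref{p:exchange} with
\[
\eta=\eta_0/10,\qquad p=p_0/100,\qquad\mathcal S_0=\{\sqrt{N_i}:i\ge1\}.
\]
Fix a large $s\in\mathcal S$, put $N=s^2$, and fix $s'\in\mathcal S$ with $s'\ge s/\theta$. It suffices to show that
\begin{equation}\label{eq:goal}
P_N(\alpha,E)\le P_{N'}(\alpha',OE^\varepsilon)+3\delta\quad\text{for all large }N'.
\end{equation}

Let $n=\lfloor\log(N'/N)/\log(s'/s)\rfloor$, and define $\lambda\le1$ by $(\lambda s/s')^n=N/N'$. Let $g$ be $\lambda$ times an $n$-th root of $O^{-1}$ with angle at most $\pi/n$. As $N'\to\infty$, $g$ tends to the identity. So we may assume $\|g-{\rm Id}\|\le\kappa$. For $0\le i\le n$, put
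\[
G_i=N^{-1}(s/s')^ig^i,\qquad a_i=N^{-1}(\lambda s/s')^i,\qquad t_i=sa_i/\theta .
\]
The lattice $G_i\z^3$ has mesh $a_i$, and $G_n^{-1}=N'O$. Moreover,
\[
t_0=\frac1{\theta s},\qquad t_{i+1}\le\theta t_i,\qquad t_i\le s'a_i,\qquad s'a_{i+1}\le sa_i .
\]

\medskip
{\bf Step 2: iteration.} Start with the loops of $G_0\LL^\alpha$ of diameter at most $R/2$. Each cluster used by $E$ meets two disjoint balls. So by \eqref{eq:anchor}, for $s$ large this family satisfies $E_{t_0}$ with probability at least $P_N(\alpha,E)-2\delta$.

For $i=0,\dots,n-1$ in turn, apply Proposition \ref{p:exchange}, transported by the similarity $(s/\theta)G_i$ of ratio $t_i$. The role of $X$ is played by the loops on $G_i\z^3$ of diameter at most $t_i$. We condition on all the other objects, which form $\WW$. This replaces the loops of diameter at most $sa_i$ by an independent copy of $G_{i+1}\LL^\alpha_{\le s'}$. That copy contains the process $X$ of the next step.

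An object of initial size $D$ is enlarged at most once by some $\eta\theta t_i\le\eta D$. Apart from this, it is enlarged by $\eta t_i$ only at steps with $t_i\le D$. Its total enlargement is thus at most $3\eta D$. The balls of $E$ are enlarged by at most $2\eta t_0\le\varepsilon/2$.

Now apply $G_n^{-1}$. We obtain a family that satisfies $N'OE^{\varepsilon/2}$ with probability at least $P_N(\alpha,E)-2\delta$. It consists of the following independent parts:
\begin{enumerate}
\item[(1)] the soup $\LL^\alpha_{\le s'}$ on $\z^3$;
\item[(2)] for each $i<n$, enlargements of the loops of a soup of intensity $\alpha$ on $G_n^{-1}G_i\z^3$ whose diameters lie in $\Delta_i$, where
\[
\Delta_0=N'\cdot(sa_0,R/2],\qquad\Delta_i=N'\cdot(sa_i,s'a_i]\quad(i\ge1);
\]
\item[(3)] enlargements of the balls of a process dominated by $\BB(3p\,1_{\{r\ge s'\}}\min(1,N'/r))$.
\end{enumerate}
In (3) we summed the intensities over $i$, using $t_{i+1}\le\theta t_i$ and $t_0\le1$. The intervals $\Delta_0,\dots,\Delta_{n-1}$ and $(0,s']$ are disjoint.

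\medskip
{\bf Step 3: return to one lattice.} Enlarge each object by a further distance $1$, except for the loops of (1) whose level $j$ satisfies $2^{j+1}\le s'$. Every intersection that was present is now witnessed by a point of $\z^3$. So, for $N'$ large, the traces of the objects on $\z^3$ satisfy $N'OE^\varepsilon$ whenever the previous family satisfied $N'OE^{\varepsilon/2}$. The radii in (3) have at most doubled. These balls are therefore covered by a process dominated by $\BB(\frac{p_0}2 1_{\{r\ge1\}}\min(1,N'/r))$.

Let $\rho=2^j>s'/2$. Define the \emph{type} of a compact set with diameter in $[\rho,2\rho)$ as the collection of closed cubes of the grid $\eta\rho\,\z^3$ that it meets. Let $\alpha\nu$ be the intensity of the loops in (1) and (2), before enlargement. We claim that, for every type $\tau$,
\begin{equation}\label{eq:types}
\nu(\tau)\le\mu^{\rm B}(\tau)+o(1)\le\mu(\tau)+o(1),
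\end{equation}
where $o(1)\to0$ as $s\to\infty$, uniformly in $j$, $\tau$, $s'$ and $N'$.

Indeed, at most two of the disjoint intervals above meet $[\rho,2\rho)$, and the corresponding lattices have mesh at most $2\rho/s$. Up to translations and dilations there are finitely many types. By \eqref{eq:vague} and the compactness of the rotation group, the images of $\mu$ under any sequence of similarities with ratio tending to $0$ converge vaguely to $\mu^{\rm B}$. By scale invariance, $\mu^{\rm B}$ gives no mass to the loops of a given diameter, nor to those at a given positive $\ell^\infty$-distance from a given point. So the sets of a given type with diameter in a given interval form a relatively compact continuity set. The convergence is uniform in the interval, because the diameter has no atoms. This proves \eqref{eq:types}.

By \eqref{eq:types}, we can split the loops of these levels into two independent Poisson processes. The first can be matched, type by type, with distinct loops of a soup $\LL^\alpha_{\le RN'}$ on $\z^3$ whose lower levels are those of (1). The second has mass $o(1)$ on each type.

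If $\gamma$ is matched with $\gamma'$, then $\gamma\subset(\gamma')^{2\eta\rho}$. For $s$ large, its enlargement lies in $(\gamma')^{9\eta\rho}$, and hence in $(\gamma')^{\eta_0\diam\gamma'}$.

Replace each unmatched loop by a random ball with radius in $(8\rho,16\rho]$ and center within distance $\rho$ of a fixed point of its cubes, chosen according to the normalized measure $r^{-4}\,\dd x\,\dd r$. This ball contains the enlarged loop. The number of types that can produce a given ball is bounded in terms of $\eta$, and all the radii are at most $8RN'$. So, for $s$ large, these balls are also dominated by $\BB(\frac{p_0}2 1_{\{r\ge1\}}\min(1,N'/r))$.

Our family is therefore dominated by the one in Proposition \ref{p:thick}, with parameters $\eta_0$, $p_0$ and $N'$. That proposition gives \eqref{eq:goal}. Letting $N'\to\infty$, then $s\to\infty$ in $\mathcal S$, and finally $\delta\to0$ completes the proof. \qed

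\begin{remark}\label{r:end}
Proposition \ref{p:compare} and the inequalities \eqref{eq:sandwich} hold for all pairs of intensities below $\alpha_1$. The exceptional intensities enter only as possible jumps of the monotone functions $\underline P(\cdot,E)$ and $\underline\xi$. Continuity of these functions would extend both theorems to every $\alpha<\alpha_1$. Continuity of the one-arm exponent is open even for the Brownian loop soup, see \cite[Section 1.2]{Gao}.
\end{remark}

\end{document}
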